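\documentclass[a4paper,11pt,reqno]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{dsfont}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathds{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ao}{\mathfrak{a}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\fL}{f_{\mathrm{LHY}}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\numberwithin{equation}{section}

\title{A Short Proof of the Lee--Huang--Yang Upper Bound \\ for the Free Energy of Dilute Bose Gases}
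\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the Lee--Huang--Yang upper bound for the free energy of a Bose gas with density $\rho$ and scattering length $\ao$, at temperatures $0\leq T\lesssim\rho\ao$. It applies to every repulsive, radial potential of finite range, hard spheres included, and the relative error is of order $(\rho\ao^3)^{2/3}|\log(\rho\ao^3)|$. The trial state is obtained from a quasi-free state by randomly deleting pairs of particles that are close to each other. This creates the short-range correlations of a Jastrow factor, but preserves the normalization exactly.
\end{abstract}

\section{Introduction}

\subsection{Setting and main result}

Let $V:\R^3\to[0,\infty]$ be a measurable, radial potential that vanishes for $|x|\geq R$ and has scattering length $\ao>0$. On the torus $\Lambda_L=\R^3/L\Z^3$, a system of $n$ bosons is described by
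\begin{equation}\label{eq:H}
H_n=\sum_{i=1}^n-\Delta_{x_i}+\sum_{1\leq i<j\leq n}V(x_i-x_j),
\end{equation}
with $V$ extended periodically. We define $H_n$ by its quadratic form on the space $L^2_s(\Lambda_L^n)$ of symmetric functions, so that $V$ may have a hard core. At temperature $T\geq0$, the free energy and its thermodynamic limit are
\begin{equation}\label{eq:f}
F_L(n)=\inf_\Gamma\big[\tr H_n\Gamma-TS(\Gamma)\big],\qquad
f(\rho,T)=\lim_{\substack{n,L\to\infty\\ n/L^3=\rho}}\frac{F_L(n)}{L^3}.
\end{equation}
Here $\Gamma$ runs over the density matrices on $L^2_s(\Lambda_L^n)$ and $S(\Gamma)=-\tr\Gamma\log\Gamma$. It is classical that the limit exists and is convex in $\rho$, with $f(0,T)=0$ \cite{Robinson,Ruelle}. For small $\rho\ao^3$ and low temperature, the work of Lee, Huang and Yang \cite{LHY} predicts that $f$ is close to
\begin{equation}\label{eq:LHY}
\fL(\rho,T)=4\pi\ao\rho^2\Big(1+\frac{128}{15\sqrt\pi}(\rho\ao^3)^{1/2}\Big)
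+\frac{T^{5/2}}{(2\pi)^3}\int_{\R^3}\log\Big(1-e^{-\sqrt{|p|^4+\frac{16\pi\rho\ao}{T}p^2}}\Big)\dd p,
\end{equation}
where the last term is absent if $T=0$.

For the ground state energy, the first term of \eqref{eq:LHY} was established in \cite{Dyson,LY}, and the second term was obtained as a lower bound in \cite{FS1,FS2}. As for upper bounds, quasi-free states give the correct second term only in the limit of soft potentials \cite{ESY}. The upper bounds of \cite{YY,BCS,BOSS}, and the simplified proof in \cite{BOS}, overcome this by creating triples of excitations, and they require $V$ to be at least square integrable. Hard spheres and general repulsive potentials were treated recently in \cite{BBCOS1,BBCOS2}, with a Jastrow factor acting on a quasi-free state.

At positive temperature, the leading effect of the interaction is known up to the critical temperature \cite{Seiringer,Yin,BBCD}. The finer formula \eqref{eq:LHY} concerns the range $T\lesssim\rho\ao$, in which the thermal term is at most of the size $(\rho\ao)^{5/2}$ of the second term. The lower bound was proved in \cite{HHNST} and extended to strong interactions, including hard spheres, in \cite{FJGMOT}. The upper bound is due to Haberberger, Hainzl, Schlein and Triay \cite{HHST}, for $V\in L^2(\R^3)$. Their trial state lives in a box whose size is tuned to the density, and it combines two Bogoliubov transformations with a long product of cubic unitaries.

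The purpose of this paper is to give a much shorter proof of the result of \cite{HHST}. We obtain it in the following stronger form.

\begin{theorem}\label{thm:main}
Let $V:\R^3\to[0,\infty]$ be measurable and radial, with $V(x)=0$ for $|x|\geq R$ and with scattering length $\ao>0$. Let $C_0>0$. There are constants $c,C>0$, depending only on $R/\ao$ and $C_0$, such that
\begin{equation}\label{eq:main}
f(\rho,T)\leq\fL(\rho,T)+C\ao\rho^2\,(\rho\ao^3)^{2/3}\,|\log(\rho\ao^3)|
\end{equation}
whenever $0<\rho\ao^3\leq c$ and $0\leq T\leq C_0\rho\ao$.
\end{theorem}

In \cite[Theorem 1]{HHST} the error is $C\ao\rho^2(\rho\ao^3)^{1/2+\epsilon}$ for some $\epsilon>0$. By \eqref{eq:main}, every $\epsilon<1/6$ is allowed. For $V\in L^2(\R^3)$ that form of the bound also holds for $\rho\ao^3>c$, with a larger constant, because the constant wave function gives $f(\rho,T)\leq\frac12\rho^2\int V$, while the thermal term is at least $-CT^{5/2}$. To our knowledge, Theorem \ref{thm:main} is new for potentials with a hard core when $T>0$. Together with \cite{FJGMOT}, it establishes \eqref{eq:LHY} for hard spheres.

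\subsection{Reduction to a soft potential and grand canonical ensemble}

Replacing $V$ by $\ao^2V(\ao\,\cdot)$ and $(\rho,T)$ by $(\rho\ao^3,T\ao^2)$ multiplies both sides of \eqref{eq:main} by $\ao^5$. From now on we therefore set $\ao=1$. We assume that $\rho$ is small and, until the last step of the proof of Theorem \ref{thm:main}, that $0<T\leq C_0\rho$. Constants never depend on $\rho$, $T$, $L$ or the chemical potential. The meaning of ``large $L$'' may depend on $\rho$ and $T$.

On the Fock space $\cF=\bigoplus_{n\geq0}L^2_s(\Lambda_L^n)$, let $\cH=\bigoplus_nH_n$, and let $\cK$ and $\cN$ be the kinetic energy and the number of particles. For $\mu\in\R$ we set
\[
Z_L(\mu)=\tr e^{-(\cH-\mu\cN)/T}=\sum_{n\geq0}e^{(\mu n-F_L(n))/T}\in[1,\infty].
\]
We need one half of the standard equivalence of ensembles. A proof is included in Appendix \ref{app:ens}.

\begin{lemma}\label{lem:ens}
We have
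\[
f(\rho,T)\leq\sup_{\mu\in\R}\ \liminf_{L\to\infty}\Big[\mu\rho-\frac{T}{L^3}\log Z_L(\mu)\Big].
\]
\end{lemma}

We are going to replace $V$ by a potential supported in a thin spherical shell of large radius. Let
\begin{equation}\label{eq:g}
\ell=\rho^{-1/6},\qquad \ell_-=\ell-\ell^{-2},\qquad g(x)=\frac{2\ell^2}{|x|^2}\,\1(\ell_-\leq|x|\leq\ell),
\end{equation}
with $\rho$ so small that $\ell_-\geq\max(R,2)$. Then $\int g=8\pi$ and $0\leq g\leq8$. By Newton's theorem, the decaying solution of $-2\Delta\omega=g$ is
\begin{equation}\label{eq:omega}
\omega(x)=\ell^2\int_{\ell_-}^{\ell}\frac{\dd s}{\max(s,|x|)}.
\end{equation}
It equals $1/|x|$ for $|x|\geq\ell$, and it equals the constant $\omega_0:=\omega(0)$ for $|x|\leq\ell_-$. Moreover,
\begin{equation}\label{eq:omega-bounds}
0\leq\omega\leq\omega_0\leq1/\ell_-\leq1/2,\qquad\text{and}\qquad \omega_0-\omega(x)\leq2\ell^{-4}\quad\text{for }|x|\leq\ell.
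\end{equation}
The soft potential is
\begin{equation}\label{eq:v}
v=\frac{g}{1-\omega_0},
\end{equation}
and $\cH_v$ denotes the operator $\cH$ with $V$ replaced by $v$.

For a density matrix $\Gamma$ on $\cF$, let $\rho_\Gamma^{(k)}(x_1,\dots,x_k)=\tr a_{x_1}^*\cdots a_{x_k}^*a_{x_k}\cdots a_{x_1}\Gamma$ be its $k$-particle density. We consider states with $\tr\cN\Gamma<\infty$ and
\begin{equation}\label{eq:apriori}
\tr\cK\Gamma\leq M\rho^2L^3,\qquad\rho_\Gamma^{(2)}\leq M\rho^2,\qquad\rho_\Gamma^{(3)}\leq M\rho^3.
\end{equation}
The next proposition is the main new step. It says that any such state can be used as a trial state for $\cH$, with its energy computed from $\cH_v$.

\begin{proposition}[Comparison to a soft potential]\label{prop:soft}
For every $M>0$ there is $C_1>0$ such that the following holds. If $L>2\ell$ and $\Gamma$ satisfies \eqref{eq:apriori}, then for all $\mu\in\R$, with $\mu_+=\max(\mu,0)$,
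\begin{equation}\label{eq:soft}
-T\log Z_L(\mu)\leq\tr(\cH_v-\mu\cN)\Gamma-TS(\Gamma)+C_1\rho^{5/3}\big(\mu_++\rho|\log\rho|\big)L^3.
\end{equation}
\end{proposition}

For the soft potential, a quasi-free state is accurate enough.

\begin{proposition}[Trial state for the soft potential]\label{prop:trial}
There are $M,C>0$ such that the following holds for every $\tilde\rho\in[\rho,2\rho]$. For large $L$ there is a density matrix $\Gamma_L$ on $\cF$ that satisfies \eqref{eq:apriori} and $\tr\cN\Gamma_L=\tilde\rho L^3$, and
\begin{equation}\label{eq:trial}
\lim_{L\to\infty}\frac1{L^3}\big[\tr\cH_v\Gamma_L-TS(\Gamma_L)\big]\leq\fL(\rho,T)+C\big(\rho^{8/3}+\rho(\tilde\rho-\rho)\big).
\end{equation}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}

Take $M$ from Proposition \ref{prop:trial} and the corresponding $C_1$ from Proposition \ref{prop:soft}. Given $\mu\in\R$, choose $\tilde\rho=\rho+C_1\rho^{5/3}$ if $\mu\geq0$, and $\tilde\rho=\rho$ if $\mu<0$. In both cases $\mu\rho-\mu\tilde\rho+C_1\rho^{5/3}\mu_+=0$. Inserting $\Gamma_L$ into \eqref{eq:soft} therefore gives
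\[
\liminf_{L\to\infty}\Big[\mu\rho-\frac T{L^3}\log Z_L(\mu)\Big]\leq\fL(\rho,T)+C\rho^{8/3}|\log\rho|,
\]
uniformly in $\mu$. By Lemma \ref{lem:ens}, this proves \eqref{eq:main} for $T>0$.

To include $T=0$, note that by the Gibbs variational principle every $n$-particle state satisfies
\[
S(\Gamma)\leq\tr\cK\Gamma-\sum_{0\neq p\in\frac{2\pi}L\Z^3}\log(1-e^{-p^2})\leq\tr H_n\Gamma+CL^3.
\]
Hence $(1-T)f(\rho,0)\leq f(\rho,T)+CT$ for $0<T<1$, and we may let $T\to0$ in \eqref{eq:main}. \qed

\subsection{Strategy of the proof of Propositions \ref{prop:soft} and \ref{prop:trial}}

Let $u$ be the zero-energy scattering solution, modified so that $u=1$ for $|x|\geq\ell$. The usual way to insert it into a wave function $\Psi$ is to multiply $\Psi$ by the Jastrow factor $\prod_{i<j}u(x_i-x_j)$ \cite{Jastrow}, which in effect replaces $V$ by a soft potential. This was combined with quasi-free states in two dimensions in \cite{FGJMO,HJ} and in three dimensions, at $T=0$, in \cite{BBCOS1,BBCOS2}. These are the constructions closest to ours. The difficulty is that the Jastrow factor reduces the norm by an amount that is exponential in the volume. One must then either work in small boxes or exhibit cancellations against the normalization. At $T>0$ one must control the change of the entropy as well.

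We proceed differently. Given the positions of the particles, we mark each pair $\{i,j\}$ independently with probability $1-u(x_i-x_j)^2$, and we delete all particles that belong to a marked pair. The deleted particles are stored in a second copy of $\cF$. Taking square roots of the probabilities yields an isometry $U:\cF\to\cF\otimes\cF$. Thus $U\Gamma U^*$ is normalized and has the same entropy as $\Gamma$.

The key point is that, if particle $i$ survives, its position has no influence on which of the other particles survive. Its kinetic energy can therefore be computed exactly. It is $\|\nabla_i(J_i\Psi)\|^2$, where
\begin{equation}\label{eq:Ji}
J_i=\prod_{j\neq i}u(x_i-x_j)
\end{equation}
contains only the pairs that involve $i$. One integration by parts now turns $V$ into $v$, up to a three-body term of size $\rho^3\ell^2$ per unit volume. This can be viewed as a counterpart, for upper bounds, of Dyson's lemma \cite{Dyson,LY}. The deleted particles have density of order $\rho^2\ell^2$, so they carry very little entropy.

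For the soft potential we use the Gibbs state of a Bogoliubov Hamiltonian. The computation is of the kind done in \cite{ESY,NRS}, and it misses \eqref{eq:LHY} by $\cO(\rho^{5/2}/\ell)$. The choice $\ell=\rho^{-1/6}$ balances this error against $\rho^3\ell^2$.

The deletion rule is borrowed from stochastic geometry. It is a soft version of Mat\'ern's first thinning \cite{Matern} (see \cite{TBB} for related versions), and the survivors are the isolated vertices of a random connection model \cite{Penrose}. Mapping $\cF$ into $\cF\otimes\cF$ by a partition of unity is familiar from localization in Fock space \cite{DG}; here the partition depends on the whole configuration. We are not aware of an earlier use of thinning to construct trial states for the Bose gas.

\medskip

\textit{Organization of the paper.} Section \ref{sec:thin} constructs $U$ and proves Proposition \ref{prop:soft}. Section \ref{sec:qf} proves Proposition \ref{prop:trial}. The appendices contain the elementary estimates on $u$ and the proof of Lemma \ref{lem:ens}. Besides the existence and convexity of the limit \eqref{eq:f}, we use only textbook facts: the properties of the scattering solution recalled below, the Gibbs variational principle, and Wick's theorem.

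\section{The thinning transformation}\label{sec:thin}

\subsection{The truncated scattering solution}

We recall from \cite[Appendix C]{LSSY} the properties of the zero-energy scattering solution $\varphi\in H^1_{\rm loc}(\R^3)$, in units where $\ao=1$. It is radial and non-decreasing in $|x|$, it equals $1-1/|x|$ for $|x|\geq R$, and
\begin{equation}\label{eq:phi}
\max(0,1-1/|x|)\leq\varphi(x)\leq1,\qquad\int_{\R^3}\Big(|\nabla\varphi|^2+\frac12V\varphi^2\Big)=4\pi.
\end{equation}
It minimizes this integral with respect to compactly supported perturbations. Hence
\begin{equation}\label{eq:EL}
\int_{\R^3}\Big(\nabla\varphi\cdot\nabla\xi+\frac12V\varphi\,\xi\Big)=0
\end{equation}
for all real, compactly supported $\xi\in H^1(\R^3)$ with $\int V\xi^2<\infty$. With $\omega$ from \eqref{eq:omega}, we define
\begin{equation}\label{eq:u}
u=\frac{\varphi+\omega-\omega_0}{1-\omega_0}.
\end{equation}
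The following properties are checked in Appendix \ref{app:u}.

\begin{lemma}\label{lem:u}
We have $0\leq u\leq1$, $u(x)=1$ for $|x|\geq\ell$, and $\int Vu^2<\infty$. For all real $\xi\in H^1_{\rm loc}(\R^3)$ with $\int V\xi^2<\infty$,
\begin{equation}\label{eq:u-eq}
\int_{\R^3}\Big(\nabla u\cdot\nabla\xi+\frac12Vu\,\xi\Big)=\frac12\int_{\R^3}v\,\xi.
\end{equation}
Moreover, $\theta=\arccos u$ belongs to $H^1(\R^3)$, and
\begin{equation}\label{eq:u-bounds}
\int_{\R^3}(1-u^2)\leq C\ell^2,\qquad\int_{\R^3}|\nabla u|\leq C\ell,\qquad\int_{\R^3}|\nabla\theta|^2\leq C\ell^4.
\end{equation}
\end{lemma}

Since $L>2\ell$, we can regard $u$ and $\theta$, like $V$ and $v$, as functions on the torus. Equation \eqref{eq:u-eq} then holds on $\Lambda_L$. It implies the following inequality for one particle among fixed scatterers.

\begin{lemma}\label{lem:one}
Let $y_1,\dots,y_m\in\Lambda_L$, let $u_j,V_j,v_j$ be the translates of $u,V,v$ by $y_j$, and let $J=\prod_ju_j$. For every $\psi\in H^1(\Lambda_L)$,
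\begin{equation}\label{eq:one}
\int\Big(|\nabla(J\psi)|^2+\frac12\sum_jV_j|J\psi|^2\Big)\leq\int|\nabla\psi|^2+\int\Big(\frac12\sum_jv_j+\sum_{j\neq k}|\nabla u_j||\nabla u_k|\Big)|\psi|^2.
\end{equation}
\end{lemma}

\begin{proof}
Assume first that $\psi$ is bounded. Put $J^{(j)}=\prod_{k\neq j}u_k$ and $\xi_j=J^{(j)}J|\psi|^2$. Then $\xi_j\in H^1(\Lambda_L)$ and $0\leq\xi_j\leq u_j|\psi|^2$, so that $\int V_j\xi_j^2<\infty$. From $\nabla J=\sum_jJ^{(j)}\nabla u_j$ we get
\begin{align*}
|\nabla(J\psi)|^2&=J^2|\nabla\psi|^2+\nabla J\cdot\nabla(J|\psi|^2)\\
&=J^2|\nabla\psi|^2+\sum_j\nabla u_j\cdot\nabla\xi_j-J|\psi|^2\sum_j\nabla u_j\cdot\nabla J^{(j)}.
\end{align*}
We add $\frac12\sum_jV_j|J\psi|^2=\frac12\sum_jV_ju_j\xi_j$, integrate, and apply \eqref{eq:u-eq} for each $j$. The left side of \eqref{eq:one} becomes
\[
\int\Big(J^2|\nabla\psi|^2+\frac12\sum_jv_j\xi_j-J|\psi|^2\sum_j\nabla u_j\cdot\nabla J^{(j)}\Big).
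\]
The claim follows from $0\leq J\leq1$, $\xi_j\leq|\psi|^2$ and $|\nabla J^{(j)}|\leq\sum_{k\neq j}|\nabla u_k|$.

For general $\psi$, apply this to $\psi\min(1,K/|\psi|)$. The truncation increases neither $|\psi|$ nor $|\nabla\psi|$, and the left side of \eqref{eq:one} is lower semicontinuous as $K\to\infty$.
\end{proof}

\subsection{The isometry \texorpdfstring{$U$}{U}}

Fix $n$ and $X=(x_1,\dots,x_n)\in\Lambda_L^n$. We write $u_{ij}=u(x_i-x_j)$, and similarly for other functions. Consider the random graph on $\{1,\dots,n\}$ in which each edge $\{i,j\}$ is present with probability $1-u_{ij}^2=\sin^2\theta_{ij}$, independently of the others. A graph $G$ has probability $A_G(X)^2$, where
\[
A_G(X)=\prod_{\{i,j\}\in G}\sin\theta_{ij}\prod_{\{i,j\}\notin G}\cos\theta_{ij}.
\]
Let $I(G)$ be the set of isolated vertices of $G$; these are the surviving particles. For $I\subset\{1,\dots,n\}$ we define
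\begin{equation}\label{eq:chi}
\chi_I(X)=\Big(\sum_{G:\,I(G)=I}A_G(X)^2\Big)^{1/2},\qquad\text{so that}\qquad\sum_I\chi_I^2=1.
\end{equation}

\begin{lemma}\label{lem:chi}
Let $1\leq i\leq n$ and let $J_i$ be as in \eqref{eq:Ji}. There are functions $\chi_I^{(i)}$, defined for $I\ni i$ and independent of $x_i$, such that
\begin{equation}\label{eq:factor}
\chi_I=J_i\,\chi_I^{(i)}\quad\text{for }I\ni i,\qquad\sum_{I\ni i}\big(\chi_I^{(i)}\big)^2=1.
\end{equation}
Furthermore,
\begin{equation}\label{eq:fisher}
\sum_I|\nabla_i\chi_I|^2\leq\sum_{j\neq i}|(\nabla\theta)_{ij}|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $i\in I$. Then $I(G)=I$ holds if and only if no edge at $i$ is present and the graph induced on the other $n-1$ vertices has $I\setminus\{i\}$ as its set of isolated vertices. These two events are independent. The first has probability $J_i^2$. The probability of the second, which we call $(\chi_I^{(i)})^2$, does not depend on $x_i$ and sums to one over $I\ni i$. This proves \eqref{eq:factor}.

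By \eqref{eq:chi} and the Cauchy--Schwarz inequality, $\sum_I|\nabla_i\chi_I|^2\leq\sum_G|\nabla_iA_G|^2$. The $A_G$ are the components of the tensor product $\bigotimes_{j<k}(\cos\theta_{jk},\sin\theta_{jk})$. Each factor is a unit vector, hence orthogonal to its own derivative. The cross terms in the product rule therefore vanish, and $\sum_G|\nabla_iA_G|^2=\sum_{j\neq i}|(\nabla\theta)_{ij}|^2$.
\end{proof}

For $\Psi\in L^2_s(\Lambda_L^n)$ we define $U\Psi\in\bigoplus_{m=0}^nL^2_s(\Lambda_L^m)\otimes L^2_s(\Lambda_L^{n-m})$ by
\begin{equation}\label{eq:U}
(U\Psi)^{(m,n-m)}(x_1,\dots,x_m;x_{m+1},\dots,x_n)=\binom nm^{1/2}\chi_{\{1,\dots,m\}}(X)\,\Psi(X).
\end{equation}
Relabelling the particles just permutes the functions $\chi_I$ accordingly. So \eqref{eq:U} is symmetric in each of the two groups of variables, and the binomial coefficient accounts for the sum over all $I$ with $|I|=m$. In particular, $\|U\Psi\|^2=\sum_I\|\chi_I\Psi\|^2=\|\Psi\|^2$. Different values of $n$ give orthogonal ranges, so we obtain an isometry $U:\cF\to\cF\otimes\cF$. The first factor holds the survivors and the second holds the deleted particles.

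\subsection{Action on the Hamiltonian}

\begin{lemma}\label{lem:action}
As quadratic forms on each $n$-particle sector,
\begin{align}
U^*(\cH\otimes1)U&\leq\cH_v+\sum_{i,j,k\ \mathrm{distinct}}|(\nabla u)_{ij}|\,|(\nabla u)_{ik}|,\label{eq:UH}\\
U^*(1\otimes\cK)U&\leq\cK+\sum_{i\neq j}|(\nabla\theta)_{ij}|^2,\label{eq:UK}\\
\cN-U^*(\cN\otimes1)U=U^*(1\otimes\cN)U&\leq\sum_{i\neq j}(1-u_{ij}^2).\label{eq:UN}
\end{align}
\end{lemma}

\begin{proof}
Let $\Psi\in H^1(\Lambda_L^n)$ be symmetric. Using $V\geq0$ and then \eqref{eq:factor}, we find
\begin{align*}
\langle U\Psi,(\cH\otimes1)U\Psi\rangle
&=\sum_I\sum_{i\in I}\int\Big(|\nabla_i(\chi_I\Psi)|^2+\frac12\sum_{j\in I\setminus\{i\}}V_{ij}|\chi_I\Psi|^2\Big)\\
&\leq\sum_{i=1}^n\sum_{I\ni i}\int\Big(|\nabla_i(\chi_I\Psi)|^2+\frac12\sum_{j\neq i}V_{ij}|\chi_I\Psi|^2\Big)\\
&=\sum_{i=1}^n\int\Big(|\nabla_i(J_i\Psi)|^2+\frac12\sum_{j\neq i}V_{ij}|J_i\Psi|^2\Big).
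\end{align*}
Lemma \ref{lem:one}, applied in the variable $x_i$ with the other variables fixed, gives \eqref{eq:UH}.

Next, $\sum_I\chi_I\nabla_i\chi_I=0$ by \eqref{eq:chi}, and so
\[
\langle U\Psi,(1\otimes\cK)U\Psi\rangle\leq\sum_{i=1}^n\sum_I\int|\nabla_i(\chi_I\Psi)|^2=\sum_{i=1}^n\int\Big(|\nabla_i\Psi|^2+\sum_I|\nabla_i\chi_I|^2|\Psi|^2\Big).
\]
With \eqref{eq:fisher}, this gives \eqref{eq:UK}.

Finally, $U$ preserves the total number of particles, and by \eqref{eq:factor}
\[
U^*(1\otimes\cN)U=\sum_{i=1}^n\sum_{I\not\ni i}\chi_I^2=\sum_{i=1}^n(1-J_i^2)\leq\sum_{i\neq j}(1-u_{ij}^2).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:soft}}

We treat the deleted particles as an ideal gas of negligible pressure. Let
\[
\cG=\rho\,\cK+4|\log\rho|\,\cN.
\]
Its partition function satisfies
\begin{equation}\label{eq:ZG}
\log\tr e^{-\cG}=-\sum_{p\in\frac{2\pi}L\Z^3}\log\big(1-\rho^4e^{-\rho p^2}\big)\leq2\rho^4\sum_{p\in\frac{2\pi}L\Z^3}e^{-\rho p^2}\leq C\rho^{5/2}L^3.
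\end{equation}
We apply the Gibbs variational principle on $\cF\otimes\cF$ to the Hamiltonian $(\cH-\mu\cN)\otimes1+T(1\otimes\cG)$ and the state $\tilde\Gamma=U\Gamma U^*$. Since $U$ is an isometry, $S(\tilde\Gamma)=S(\Gamma)$. Hence
\begin{equation}\label{eq:gibbs}
-T\log Z_L(\mu)\leq\tr\big[(\cH-\mu\cN)\otimes1\big]\tilde\Gamma-TS(\Gamma)+T\tr(1\otimes\cG)\tilde\Gamma+T\log\tr e^{-\cG}.
\end{equation}
Lemma \ref{lem:action}, together with \eqref{eq:apriori} and \eqref{eq:u-bounds}, shows that
\begin{align*}
\tr(\cH\otimes1)\tilde\Gamma&\leq\tr\cH_v\Gamma+C\rho^3\ell^2L^3,\\
\tr(1\otimes\cK)\tilde\Gamma&\leq C\rho^2\ell^4L^3,\\
0\leq\tr\cN\Gamma-\tr(\cN\otimes1)\tilde\Gamma=\tr(1\otimes\cN)\tilde\Gamma&\leq C\rho^2\ell^2L^3,
\end{align*}
where $C$ depends on $M$. Recall that $\ell^2=\rho^{-1/3}$. The first term on the right of \eqref{eq:gibbs} is thus at most $\tr(\cH_v-\mu\cN)\Gamma+C(\rho^{8/3}+\mu_+\rho^{5/3})L^3$. By \eqref{eq:ZG}, the last two terms add up to at most
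\[
CT\big(\rho^{7/3}+\rho^{5/3}|\log\rho|+\rho^{5/2}\big)L^3.
\]
Since $T\leq C_0\rho$, this proves \eqref{eq:soft}. \qed

\section{The trial state for the soft potential}\label{sec:qf}

\subsection{Definition and properties of \texorpdfstring{$\Gamma_L$}{the state}}

The Fourier transform of $g$ is
\[
\hat g(p)=\int_{\R^3}g(x)e^{-ip\cdot x}\dd x=8\pi\ell^2\int_{\ell_-}^\ell\frac{\sin(s|p|)}{s|p|}\dd s.
\]
It satisfies $|\hat g|\leq8\pi$, and it is non-negative for $|p|\leq\pi/\ell$. Since $\rho\ell^2$ is small, it follows that
\begin{equation}\label{eq:t}
t_p:=\frac{\rho\,\hat g(p)}{p^2}\qquad\text{satisfies}\qquad-\frac14\leq t_p\leq\frac{8\pi\rho}{p^2}
\end{equation}
for all $p\in\R^3\setminus\{0\}$. We can therefore define
\[
E_p=p^2\sqrt{1+2t_p},\qquad\nu_p=\frac1{e^{E_p/T}-1},\qquad\tau_p=-\frac14\log(1+2t_p).
\]

Let $\Lambda_+^*=\frac{2\pi}L\Z^3\setminus\{0\}$, and let $a_p^*,a_p$ be the creation and annihilation operators of the normalized plane waves. Let $\Gamma_0$ be the Gibbs state of $\sum_{p\in\Lambda_+^*}E_pa_p^*a_p$ at temperature $T$, with the zero mode empty. We set
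\begin{equation}\label{eq:GammaL}
\Gamma_L=We^{\cB}\,\Gamma_0\,e^{-\cB}W^*,\qquad W=e^{\sqrt{\rho_0L^3}\,(a_0^*-a_0)},\qquad\cB=\frac12\sum_{p\in\Lambda_+^*}\tau_p\big(a_p^*a_{-p}^*-a_pa_{-p}\big),
\end{equation}
with a condensate density $\rho_0>0$ to be fixed below. Here $W^*a_xW=a_x+\sqrt{\rho_0}$ and $e^{-\cB}a_pe^{\cB}=\cosh(\tau_p)a_p+\sinh(\tau_p)a_{-p}^*$. So $\Gamma_L$ is quasi-free, and for $p\in\Lambda_+^*$ the expectations of $a_p^*a_p$ and $a_pa_{-p}$ are, respectively,
\begin{equation}\label{eq:gamma-alpha}
\gamma_p=\Big(\nu_p+\frac12\Big)\frac{1+t_p}{\sqrt{1+2t_p}}-\frac12,\qquad\alpha_p=-\Big(\nu_p+\frac12\Big)\frac{t_p}{\sqrt{1+2t_p}}.
\end{equation}
We use these formulas for all $p\in\R^3\setminus\{0\}$, and we also introduce
\begin{equation}\label{eq:beta}
\beta_p=\gamma_p+\alpha_p+\frac{t_p}2=\frac12\Big(\frac1{\sqrt{1+2t_p}}-1+t_p\Big)+\frac{\nu_p}{\sqrt{1+2t_p}}.
\end{equation}

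\begin{lemma}\label{lem:coeff}
We have $\gamma_p,\beta_p\geq0$, and
\begin{equation}\label{eq:coeff}
\int_{\R^3}(\gamma_p+\beta_p)\dd p\leq C\rho^{3/2},\qquad\int_{\R^3}p^2\gamma_p\dd p\leq C\rho^2,\qquad\int_{\R^3}|\alpha_p|\dd p\leq C\rho.
\end{equation}
\end{lemma}

\begin{proof}
For $t\geq-1/4$, both $\frac{1+t}{\sqrt{1+2t}}-1$ and $\frac1{\sqrt{1+2t}}-1+t$ lie between $0$ and $C\min(|t|,t^2)$. Also $\nu_p\leq\min(T/E_p,6T^3/E_p^3)$. It follows that
\begin{equation}\label{eq:pointwise}
0\leq\gamma_p,\ \beta_p\leq C\min\big(|t_p|,t_p^2\big)+C\min\Big(\frac T{p^2},\frac{T^3}{|p|^6}\Big).
\end{equation}
Since $|t_p|\leq8\pi\rho/p^2$ and $T\leq C_0\rho$, this gives the first bound in \eqref{eq:coeff}. Splitting the integral at $|p|=1$, we have
\[
\int_{\R^3}\frac{|\hat g(p)|}{p^2}\dd p\leq C\big(\|g\|_1+\|g\|_2\big)\leq C.
\]
Hence $\int|t_p|\dd p\leq C\rho$ and $\int p^2t_p^2\dd p\leq C\rho^2$. The second bound now follows from \eqref{eq:pointwise}, and the third from $\alpha_p=\beta_p-\gamma_p-t_p/2$.
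\end{proof}

For fixed $\rho$ and $T$, an integration by parts shows that $\hat g(p)=\cO(|p|^{-2})$ at infinity. By \eqref{eq:pointwise}, the functions $\gamma_p$, $\alpha_p$, $p^2\gamma_p$, $E_p\nu_p$ and $\log(1-e^{-E_p/T})$ are then bounded in modulus by a multiple of $\min(|p|^{-2},|p|^{-4})$, and they are continuous for $p\neq0$. By dominated convergence, all Riemann sums below converge to the corresponding integrals as $L\to\infty$. In particular,
\[
\gamma_L(x):=\frac1{L^3}\sum_{p\in\Lambda_+^*}\gamma_pe^{ip\cdot x}\ \longrightarrow\ \gamma(x):=\int_{\R^3}\gamma_pe^{ip\cdot x}\frac{\dd p}{(2\pi)^3}
\]
for every $x$. We define $\alpha_L(x)$, $\alpha(x)$ and $\beta(x)$ in the same way. All these functions are real and even.

\subsection{Proof of Proposition \ref{prop:trial}}

\emph{Density and a priori bounds.} We choose $\rho_0=\tilde\rho-\gamma_L(0)$, so that $\tr\cN\Gamma_L=\tilde\rho L^3$. By Lemma \ref{lem:coeff}, for large $L$ we have $0<\rho_0\leq2\rho$ and
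\[
\tr\cK\Gamma_L=\sum_{p\in\Lambda_+^*}p^2\gamma_p\leq C\rho^2L^3,\qquad\|\gamma_L\|_\infty+\|\alpha_L\|_\infty\leq C\rho.
\]
By Wick's theorem, $\rho^{(k)}_{\Gamma_L}$ is a finite sum of products of $k$ factors, each of the form $\rho_0$, $\gamma_L(x_i-x_j)$ or $\alpha_L(x_i-x_j)$. This proves \eqref{eq:apriori}, with $M$ independent of $\tilde\rho$. For $k=2$, Wick's theorem gives
\[
\rho^{(2)}_{\Gamma_L}(x,0)=\tilde\rho^{\,2}+2\rho_0\big(\gamma_L(x)+\alpha_L(x)\big)+\gamma_L(x)^2+\alpha_L(x)^2.
\]
With $\sigma=\gamma+\alpha$, this converges as $L\to\infty$, boundedly and pointwise, to
\begin{equation}\label{eq:P}
P(x)=\tilde\rho^{\,2}+2\big(\tilde\rho-\gamma(0)\big)\sigma(x)+\sigma(x)^2-2\gamma(x)\alpha(x).
\end{equation}
Moreover, $S(\Gamma_L)=S(\Gamma_0)$ and $-TS(\Gamma_0)=\sum_{p\in\Lambda_+^*}[T\log(1-e^{-E_p/T})-E_p\nu_p]$. The limit in \eqref{eq:trial} therefore exists and equals
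\begin{equation}\label{eq:limit}
\Phi:=\int_{\R^3}\Big[p^2\gamma_p-E_p\nu_p+T\log\big(1-e^{-E_p/T}\big)\Big]\frac{\dd p}{(2\pi)^3}+\frac12\int_{\R^3}vP.
\end{equation}

\emph{Interaction energy.} Let $\delta=\rho^{8/3}+\rho(\tilde\rho-\rho)$. Since $\rho\,\hat\omega(p)=t_p/2$, the definition \eqref{eq:beta} says that $\sigma=\beta-\rho\omega$. By Lemma \ref{lem:coeff} and \eqref{eq:omega-bounds},
\[
|\gamma|,\ |\beta|\leq C\rho^{3/2},\qquad|\sigma|,\ |\alpha|\leq C\rho/\ell.
\]
As $\rho^{5/2}/\ell=\rho^{8/3}$, we deduce from \eqref{eq:P} that $P=(\rho+\sigma)^2+\cO(\delta)$. Next we use the identity
\[
\frac{(\rho+\sigma)^2}{1-\omega_0}=\rho^2(1+\omega_0)+2\rho\sigma+\frac{(\sigma+\rho\omega_0)^2}{1-\omega_0}.
\]
On the support of $g$ we have $0\leq\omega_0-\omega\leq2\rho^{2/3}$ by \eqref{eq:omega-bounds}, and hence $\sigma+\rho\omega_0=\beta+\rho(\omega_0-\omega)=\cO(\rho^{3/2})$. It follows that
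\[
vP=g\,\big(\rho^2+\rho^2\omega+2\rho\sigma+\cO(\delta)\big).
\]
With $\int g=8\pi$ and Parseval's identity, we obtain
\begin{equation}\label{eq:interaction}
\frac12\int_{\R^3}vP=4\pi\rho^2+\int_{\R^3}p^2\Big[\frac{t_p^2}4+t_p(\gamma_p+\alpha_p)\Big]\frac{\dd p}{(2\pi)^3}+\cO(\delta).
\end{equation}

\emph{Conclusion.} From \eqref{eq:gamma-alpha},
\[
p^2\gamma_p+p^2t_p(\gamma_p+\alpha_p)=E_p\nu_p+\frac{p^2}2\Big(\sqrt{1+2t_p}-1-t_p\Big).
\]
Inserting \eqref{eq:interaction} into \eqref{eq:limit} and writing $h(t)=\sqrt{1+2t}-1-t+t^2/2$, we arrive at
\begin{equation}\label{eq:Phi}
\Phi=4\pi\rho^2+\int_{\R^3}\Big[\frac{p^2}2h(t_p)+T\log\Big(1-e^{-p^2\sqrt{1+2t_p}/T}\Big)\Big]\frac{\dd p}{(2\pi)^3}+\cO(\delta).
\end{equation}
Since $h'(t)=(1+2t)^{-1/2}-1+t\geq0$, the integrand is increasing in $t_p$. By \eqref{eq:t}, we get an upper bound if we replace $t_p$ by $8\pi\rho/p^2$. After the substitution $p\mapsto\sqrt T\,p$, the logarithm then gives the thermal term in \eqref{eq:LHY}. The other term becomes
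\[
\frac{(8\pi\rho)^{5/2}}{4\pi^2}\int_0^\infty\Big(k^3\sqrt{k^2+2}-k^4-k^2+\frac12\Big)\dd k=\frac{(8\pi\rho)^{5/2}}{4\pi^2}\cdot\frac{8\sqrt2}{15}=4\pi\rho^2\,\frac{128}{15\sqrt\pi}\,\rho^{1/2}.
\]
Thus $\Phi\leq\fL(\rho,T)+C\delta$, which is \eqref{eq:trial}. \qed

\appendix

\section{Proof of Lemma \ref{lem:u}}\label{app:u}

Write $r=|x|$. By \eqref{eq:omega} and \eqref{eq:u}, we have $u=\varphi/(1-\omega_0)$ for $r\leq\ell_-$ and $u=1$ for $r\geq\ell$. In the shell $\ell_-\leq r\leq\ell$,
\begin{equation}\label{eq:uprime}
u'(r)=\frac{\ell^2(\ell-r)}{(1-\omega_0)r^2},\qquad\text{so that}\qquad\ell-r\leq u'(r)\leq8(\ell-r).
\end{equation}
Thus $u$ is non-decreasing in $r$ and takes values in $[0,1]$. Since $Vu=V\varphi/(1-\omega_0)$, we have $\int Vu^2<\infty$, and \eqref{eq:u-eq} follows from \eqref{eq:EL} and $-2\Delta\omega=g$. The test function need not have compact support, because all terms in \eqref{eq:u-eq} vanish for $r>\ell$.

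By \eqref{eq:phi}, $1-u=(1-\varphi-\omega)/(1-\omega_0)\leq2/r$. This gives
\[
\int_{\R^3}(1-u^2)\leq8\pi\ell^2,\qquad\int_{\R^3}|\nabla u|=4\pi\int_0^\ell r^2u'\dd r=8\pi\int_0^\ell r(1-u)\dd r\leq16\pi\ell.
\]
The function $\theta$ is continuous across $r=\ell$ and vanishes for $r\geq\ell$. For $r<\ell$ we have $|\nabla\theta|^2\leq|\nabla u|^2/(1-u)$. In the shell, \eqref{eq:uprime} implies $1-u\geq(\ell-r)^2/2$, so $|\nabla\theta|^2\leq128$ there, and the shell has volume at most $4\pi$. For $r\leq\ell_-$, monotonicity gives $1-u\geq\ell^{-4}/2$, so $|\nabla\theta|^2\leq8\ell^4|\nabla\varphi|^2$. With \eqref{eq:phi}, we conclude that $\int|\nabla\theta|^2\leq C\ell^4$. \qed

\section{Proof of Lemma \ref{lem:ens}}\label{app:ens}

We use the standard passage from periodic to Dirichlet boundary conditions; compare \cite{Robinson,BCS,HHST}. Let $L$ be large, $b=\sqrt L>R$ and $\tilde L=L+2b$. Define $q(s)=\sin(\pi s/2b)$ on $[0,b]$, $q(s)=1$ on $[b,L]$, $q(s)=\cos(\pi(s-L)/2b)$ on $[L,L+b]$, and $q(s)=0$ elsewhere. Then
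\[
\sum_{k\in\Z}q(s+kL)^2=1,\qquad\sum_{k\in\Z}q'(s+kL)^2\leq\frac{\pi^2}{4L}.
\]
Multiply a periodic $n$-particle wave function by $q$ in each of its $3n$ coordinates. This is an isometry into the functions on $[0,L+b]^{3n}$, and the result satisfies Dirichlet boundary conditions. It increases the kinetic energy by at most $8n/L$. It does not increase the interaction energy, since $V$ is bounded by its periodic extension.

Apply this map to the Gibbs state of $H_n$, and place $k^3$ copies of the result, spaced by $\tilde L$, in the torus of side $k\tilde L$. The copies have disjoint supports and do not interact, so their energies and entropies add up. Letting $k\to\infty$, we find
\[
\tilde L^3f(n/\tilde L^3,T)\leq F_L(n)+8n/L\qquad\text{for all }n\geq0.
\]
The convex function $f(\cdot,T)$ is finite at small densities, so it has a supporting line at $\rho$, of slope $\mu_*$ say. Hence
\[
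F_L(n)\geq\tilde L^3\big(f(\rho,T)-\mu_*\rho\big)+(\mu_*-8/L)\,n.
\]
For $\mu<\mu_*$ and large $L$, we can now bound $Z_L(\mu)$ by a convergent geometric series, and we obtain
\[
\liminf_{L\to\infty}\Big[\mu\rho-\frac T{L^3}\log Z_L(\mu)\Big]\geq f(\rho,T)-(\mu_*-\mu)\rho.
\]
The lemma follows by letting $\mu\uparrow\mu_*$. \qed

\end{document}
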